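\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\nd}{\mathsf{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\allowdisplaybreaks

\begin{document}

\title{Efficient Bayesian nonparametrics for moment conditions\\ with dependent data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a proper prior on the stationary processes that satisfy a given set of moment conditions. It does not depend on the sample size, and the marginal prior of the parameter can be chosen freely. We find the posterior exactly and prove that it converges in total variation to the normal law of efficient GMM inference, with the correct long run variance. The model may be overidentified and the moment functions discontinuous. The dependence is restricted only by ergodicity and a martingale approximation, which holds under the condition of Hansen (1982). Under polynomial rate conditions the result extends to countably many moments. For conditional moment restrictions the posterior then attains Chamberlain's bound, with no smoothness assumed of the optimal instrument.
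\end{abstract}

\section{Introduction}

\subsection{Overview}

The generalized method of moments (GMM) of Hansen (1982) needs no likelihood. It allows an unknown distribution, unknown serial dependence and more equations than parameters, and it combines the equations optimally. Can a Bayesian do the same, using only a fixed prior and Bayes' rule?

Bornn, Shephard and Solgi (2019) gave a coherent Bayesian treatment of moment conditions with a substantive prior on the parameter. Their data are i.i.d.\ with finite support, and they do not develop a large sample theory for the posterior. We answer the question in Hansen's setting.

Theorem \ref{th:finite} shows that one explicit prior, concentrated on the model, has a posterior which asymptotically reproduces efficient GMM with autocorrelation robust standard errors. The user supplies no weight matrix and no tuning sequence indexed by the sample size. Theorem \ref{th:infinite} does the same for countably many moments, and Corollary \ref{cor} specializes it to conditional moment restrictions. To our knowledge these are the first such results for the exact posterior of a nonparametric prior in a general moment model with unknown serial dependence.

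\subsection{The conceptual challenge}

Let $Z=(Z_1,\dots,Z_n)$ be a stretch of a stationary process with law $Q$, and suppose
\begin{equation}\label{moment}
\E_Q\,g(Z_t,\beta)=0 .
\end{equation}
The nuisance parameter $Q$ is now the law of a whole process. A prior which learns too little about the dependence gives the wrong variance. A prior which tries to learn too much can shift the center by more than $n^{-1/2}$.

We build $Q$ by joining independent blocks of length $\ell$. The law of a block is a Dirichlet process conditioned on \eqref{moment}, and $\ell$ has a fixed prior. A Dirichlet process expects repetitions: the chance of $N$ distinct draws is roughly $1/N!$. A sample without repeated blocks is therefore strong evidence that the blocks are long. Against a prior tail $\exp(-\ell^\gamma)$ this puts $\ell$ at the order $(n\log n)^{1/(1+\gamma)}$. For $\gamma>1$ that is long enough to capture the dependence, and short enough for the influence of the base measure to vanish.

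Two difficulties remain. First, the true law typically has no Kullback--Leibler neighborhood of positive prior mass, so the usual semiparametric arguments are unavailable. Second, conditioning on \eqref{moment} makes the likelihood of $\beta$ the value of a density at a single point. Weak convergence of a bootstrap says nothing about such a value. We prove a local limit theorem and tail bounds which hold simultaneously over all relevant block lengths and block positions.

\subsection{Literature on classical analysis of moments}

Hansen (1982, 1985) derived the optimal GMM variance for finitely and infinitely many moments. Chamberlain (1987) showed that for i.i.d.\ data these are the semiparametric bounds. Donald, Imbens and Newey (2003) attain the conditional bound with a growing list of instruments. Our treatment of nonsmooth moments follows Pakes and Pollard (1989). Blocking is due to Carlstein (1986) and K\"unsch (1989), and Kitamura (1997) brought it to empirical likelihood.

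\subsection{Literature on Bayesian analysis of moments}

Chamberlain and Imbens (2003) solve the moment equations under the Bayesian bootstrap of Rubin (1981). Kitamura and Otsu (2011) project a Dirichlet prior onto the model, and Li, Kankanala and Ro\v{c}kov\'a (2026) prove normal limits for projected posterior draws. Kessler, Hoff and Dunson (2015) combine a marginal prior with a conditioned nonparametric one.

Closest to our construction is the conditional Dirichlet process of Lee, Lee, Lee and Jo (2025), who establish its conjugacy and its urn formula for i.i.d.\ sampling. Their normal limit theorem assumes a quadratic expansion and a global separation property of the marginal likelihood. Here the behavior of that likelihood is derived from conditions on the data. Sueishi (2024) gives a semiparametric Bernstein--von Mises theorem for finitely many moments and i.i.d.\ data.

Other work replaces the likelihood. Kim (2002) and Chernozhukov and Hong (2003) use a GMM criterion and allow dependence. Lazar (2003), Schennach (2005) and Chib, Shin and Simoni (2018) use empirical likelihood or its exponentially tilted form, which Schennach obtains from a limit of priors. Exponential weights on blocks of a chosen length have been used as a resampling device, for example by Goulet Coulombe (2020).

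For conditional moments with independent data, Chib, Shin and Simoni (2022) attain Chamberlain's bound using tilted empirical likelihood and a number of instruments chosen according to $n$. Norets (2015) attains it in linear regression with a smooth variance function. Walker (2024) attains it in general, for a minimum distance functional under a prior on unrestricted conditional densities; his conditions are verified under smoothness of the density and the optimal residual.

\subsection{Outline of the paper}

Section \ref{s:model} builds the prior. Section \ref{s:inf} gives the posterior and the main theorems. Section \ref{s:cond} treats conditional moments, and Section \ref{s:conc} concludes. All proofs are in the Appendices.

\section{Bayesian moment condition models for time series}\label{s:model}

\subsection{The model}

The $Z_t$ take values in a Polish space, and $\beta$ lies in a compact set $\Theta\subset\R^p$. The function $g=(g_1,g_2,\dots)$ is jointly measurable and has $r\le\infty$ coordinates. If $r=\infty$ its values are square summable. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_k$ for the $L^k$ norm. A superscript, as in $g^k$, selects the first $k$ coordinates of a vector. Put $M(z)=\sup_\beta|g(z,\beta)|<\infty$. Suprema over $\beta$ are assumed measurable.

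Throughout, the true process almost surely has no ties: $Z_s\ne Z_t$ for $s\neq t$. For discrete data one enlarges the sample space by attaching an independent uniform label to each observation. The values of the labels do not enter the posterior of $\beta$.

\subsection{Conditioning a Dirichlet process}

Let $\alpha$ be a measure of mass $a$ on a Polish space, and let $x$ be an $\R^K$-valued function with $\int|x|^2\dd\alpha<\infty$. Let $\mu$ be $\alpha$ plus finitely many unit point masses, and let $\Gamma$ be the gamma process with shape measure $\mu$. Then $\Gamma/\Gamma(1)$ is a Dirichlet process (Ferguson, 1973), independent of $\Gamma(1)$. The characteristic function of $\Gamma(x)=\int x\,\dd\Gamma$ is
\[
\varphi_\mu(t)=\exp\Big\{-\int\log(1-\ii t'x)\,\dd\mu\Big\}.
\]
If $\varphi_\alpha$ is integrable then so is $\varphi_\mu$, and $\Gamma(x)$ has a bounded continuous density. Its value at zero is
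\[
q(\mu)=(2\pi)^{-K}\int\varphi_\mu(t)\,\dd t .
\]
Write $(u)_N=u(u+1)\cdots(u+N-1)$, and let
\[
\alpha^{[N]}(\dd b)=\prod_{i=1}^N\Big(\alpha+\sum_{j<i}\delta_{b_j}\Big)(\dd b_i)
\]
be the unnormalized urn law of Blackwell and MacQueen (1973).

\begin{proposition}\label{p:urn}
Suppose $\varphi_\alpha$ is integrable, $q(\alpha)>0$ and $a>K$. There is a unique law $\D(\alpha,x)$ for a random probability measure $F$ such that, for every $N$, the joint law of $N$ draws from $F$ is
\begin{equation}\label{urn}
\frac{q(\alpha+\sum_{i\le N}\delta_{b_i})}{q(\alpha)\,(a-K)_N}\ \alpha^{[N]}(\dd b).
\end{equation}
Almost surely $\int x\,\dd F=0$. Given the draws, $F$ has law $\D(\alpha+\sum_i\delta_{b_i},x)$.
\end{proposition}

When the Dirichlet mean $\Gamma(x)/\Gamma(1)$ has a bounded density which is continuous at zero, its value there is $(\mu(1)-K)_K\,q(\mu)$. Then \eqref{urn} is the formula of Lee et al.\ (2025). We use the gamma process because it defines the conditional law at the particular value zero, while a disintegration is determined only at almost every value.

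\subsection{Parameter space and prior}

Choose a probability density $\pi$ on $\Theta$, a number $\gamma>1$ and a probability measure $H$ on the sample space. The following condition involves only $g$ and this choice of $H$.

\medskip\noindent\textbf{Assumption A.} \emph{$H$ has no atoms, $\int e^{\delta M}\dd H<\infty$ for some $\delta>0$, and $\beta\mapsto g(\cdot,\beta)$ is continuous in $L^1(H)$. For every $\beta$, every finite $k\le r$ and every nonzero $u\in\R^k$, $H\{u'g^k(\cdot,\beta)>0\}>0$.}

\medskip
We show in Appendix \ref{a:prior} that there are then $c_k\in(0,1]$ with
\begin{equation}\label{anti}
H\{|u'g^k(\cdot,\beta)-y|>c_k\}\ge c_k\qquad\text{for all }|u|=1,\ y\in\R,\ \beta\in\Theta .
\end{equation}
To each block length $\ell$ attach a number of moments $K_\ell\ge1$ and a mass $a_\ell\ge(2K_\ell+2)/c_{K_\ell}$. If $r<\infty$, take $K_\ell=r$ and $a_\ell$ constant. If $r=\infty$, let $K_\ell$ be nondecreasing and tend to infinity so slowly that we can arrange
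\[
K_{2\ell}\le K_\ell+1,\qquad K_\ell=O(\log\log\ell),\qquad a_\ell=O(\log\ell).
\]
For a block $b=(z_1,\dots,z_\ell)$ put
\[
x_{\ell,\beta}(b)=\sum_{t=1}^\ell g^{K_\ell}(z_t,\beta),\qquad \alpha_\ell=a_\ell H^{\otimes\ell},
\]
and let $q_{\ell,\beta}$ be the corresponding function $q$. The prior $\Pi$ is defined in four steps.
\begin{enumerate}
\item Draw $\beta$ from $\pi$.
\item Draw $\ell\ge1$ with probability $e^{-\ell^\gamma}q_{\ell,\beta}(\alpha_\ell)/A(\beta)$, where $A(\beta)$ normalizes.
\item Draw $F$ from $\D(\alpha_\ell,x_{\ell,\beta})$.
\item Let $Q$ be the law of a two-sided concatenation of independent blocks from $F$, with the time origin uniform within a block.
\end{enumerate}
The factor $q_{\ell,\beta}(\alpha_\ell)$ in step 2 reflects that the whole mixture over $\ell$ is being conditioned on the moments.

\begin{proposition}\label{p:prior}
Under Assumption A, $\Pi$ is a well defined probability measure, and $A$ is positive and continuous. The marginal density of $\beta$ is $\pi$. Almost surely $Q$ is stationary and $\E_Q\,g^{K_\ell}(Z_t,\beta)=0$. In particular, if $r<\infty$ then $\Pi$ is concentrated on the model \eqref{moment}.
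\end{proposition}

\begin{example}[Instrumental variables]\label{ex:iv}
Let $z=(y,w,v)$ and $g(z,\beta)=v(y-w'\beta)$, with $r\ge p$ instruments $v$. Every nonsingular Gaussian $H$ satisfies Assumption A. It need not resemble the law of the data.
\end{example}

\section{Inference}\label{s:inf}

\subsection{Likelihood and posterior}

Suppose the block containing time $1$ ends at time $s\in\{1,\dots,\ell\}$. The pair $(\ell,s)$ cuts $\{1,\dots,n\}$ into consecutive intervals $T_1,\dots,T_N$, where $n/\ell\le N\le n/\ell+2$. The first and last blocks may be only partly observed. Put $\kappa=1$ if $N\ge2$ and $|T_1|+|T_N|\le\ell$, and $\kappa=0$ otherwise.

Complete the data to whole blocks $B_1,\dots,B_N$ as follows. With probability $\kappa/(a_\ell+\kappa)$, make $B_1$ and $B_N$ the same block, which begins with the data in $T_N$ and ends with the data in $T_1$. In either case fill the remaining positions independently from $H$.

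\begin{proposition}\label{p:post}
Under Assumption A, for samples without ties, a version of the posterior density of $\beta$ is
\begin{equation}\label{post}
\pi(\beta|Z)\propto\frac{\pi(\beta)}{A(\beta)}\sum_{\ell=1}^\infty\sum_{s=1}^\ell\omega_{\ell,s}\,f_{\ell,s}(\beta),
\qquad
\omega_{\ell,s}=\frac{e^{-\ell^\gamma}}{\ell}\,\frac{a_\ell^{N-1}(a_\ell+\kappa)}{(a_\ell-K_\ell)_N}.
\end{equation}
Here, with the expectation taken over the completion,
\[
f_{\ell,s}(\beta)=\E\,q_{\ell,\beta}\Big(\alpha_\ell+\sum_{i=1}^N\delta_{B_i}\Big)
=\frac1{(2\pi)^{K_\ell}}\,\E\int\frac{\varphi_{\alpha_\ell}(t)\,\dd t}{\prod_{i=1}^N\{1-\ii t'x_{\ell,\beta}(B_i)\}} .
\]
\end{proposition}

The reciprocal product is the dual objective of blockwise empirical likelihood. Empirical likelihood minimizes it over real multipliers, whereas Bayes' rule integrates it over imaginary ones.

As is customary with Dirichlet priors, we use this explicit version whether or not the law of the data is dominated by $H^{\otimes n}$. This matters when $Z_t$ stacks several lags of a series. Suppose $H$ has full support and, for each $z$, $g(\cdot,\beta)$ is continuous at $z$ for almost every $\beta$. By dominated convergence \eqref{post} is then continuous in total variation as a function of the sample, so it is the only continuous version on samples without ties.

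\subsection{Finitely many moments}

From now on the data have a fixed stationary law $P$. Put $m(\beta)=\E_Pg(Z_t,\beta)$ and $\bar g_n(\beta)=n^{-1}\sum_{t\le n}g(Z_t,\beta)$.

\medskip\noindent\textbf{Assumption B.}
\begin{enumerate}
\item[(a)] \emph{$m$ is continuous and has a unique zero $\beta_0$, interior to $\Theta$. It is differentiable at $\beta_0$ with injective derivative $G$. The density $\pi$ is continuous and positive at $\beta_0$.}
\item[(b)] \emph{There are square integrable $d_t$ such that $(Z_t,d_t)$ is stationary and ergodic, $\E(d_t|d_{t-1},d_{t-2},\dots)=0$, and}
\[
\varepsilon_n^2=\frac1n\E\max_{j\le n}\Big|\sum_{t\le j}\{g(Z_t,\beta_0)-d_t\}\Big|^2\to0 .
\]
\emph{Each leading $k\times k$ block $\Omega_k$ of the long run variance $\Omega=\E d_td_t'$ is nonsingular.}
\item[(c)] \emph{$\E\sup_{|\beta-\beta_0|\le u}|g(Z_t,\beta)-g(Z_t,\beta_0)|^2\le Cu$ for all $u>0$, and}
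\[
D_n=\sup_{\beta\in\Theta}\frac{\sqrt n\,|\bar g_n(\beta)-\bar g_n(\beta_0)-m(\beta)|}{1+\sqrt n\,|\beta-\beta_0|}\to0\quad\text{\emph{in probability}}.
\]
\end{enumerate}

Let $r<\infty$, let $P$ be ergodic and let $w_t=g(Z_t,\beta_0)$ be square integrable, with natural filtration $\mathcal F_t$. Gordin and Peligrad (2011, Section 3) show that the approximation in (b) holds if
\[
\E(w_0|\mathcal F_{-\infty})=0\quad\text{and}\quad\sum_j\|\E(w_0|\mathcal F_{-j})-\E(w_0|\mathcal F_{-j-1})\|_2<\infty .
\]
This is the dependence condition of Hansen (1982). They also obtain it when $w_t$ has $2+\delta$ moments and the strong mixing coefficients, raised to the power $\delta/(2+\delta)$, are summable.

If $\Theta$ is convex and $g$ is continuously differentiable in $\beta$, with a square integrable bound on the derivative, then (c) follows from the uniform ergodic theorem. Condition (c) also allows indicator functions.

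\begin{theorem}\label{th:finite}
Let $r<\infty$ and let Assumptions A and B hold. Put
\[
\I=G'\Omega^{-1}G,\qquad S_t=G'\Omega^{-1}d_t,\qquad \Delta_n=-\I^{-1}n^{-1/2}\sum_{t\le n}S_t .
\]
Then $\Delta_n$ converges in law to $\mathcal N(0,\I^{-1})$, and
\begin{equation}\label{bvm}
\Big\|\,\Pi\big\{\sqrt n(\beta-\beta_0)\in\cdot\,\big|\,Z\big\}-\mathcal N(\Delta_n,\I^{-1})\Big\|_{\mathrm{TV}}\to0\quad\text{in }P\text{-probability}.
\end{equation}
\end{theorem}

The efficient GMM estimator has the usual expansion $\sqrt n(\hat\beta-\beta_0)=\Delta_n+o_P(1)$. So the posterior of $\beta$ merges with $\mathcal N\{\hat\beta,(nG'\Omega^{-1}G)^{-1}\}$. Equal tailed credible intervals are asymptotically valid confidence intervals of the optimal GMM length. The same prior does this for every $P$ satisfying Assumption B, and no rate is required in any of its limits.

In Example \ref{ex:iv} it is enough that the data are ergodic, that $V_tW_t'$ is square integrable with mean of rank $p$, and that $V_t(Y_t-W_t'\beta_0)$ satisfies Hansen's condition with nonsingular long run variance, at an interior point $\beta_0$ where $\pi$ is continuous and positive.

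\subsection{Countably many moments}

For $r=\infty$ we ask that the limits hold at some polynomial rate, however slow. The prior does not use this rate.

\medskip\noindent\textbf{Assumption C.} \emph{For some $\delta\in(0,1]$, $\E|d_t|^{2+\delta}<\infty$, $|m(\beta)-G(\beta-\beta_0)|\le C|\beta-\beta_0|^{1+\delta}$ and}
\[
\varepsilon_n+D_n+\Big\|n^{-1}\sum_{t\le n}d_td_t'-\Omega\Big\|=O_P(n^{-\delta}).
\]
\emph{The smallest eigenvalue of $\Omega_k$ is at least $\exp(-Ck^C)$ for some $C$.}

\medskip
Let $G_k$ be the first $k$ rows of $G$. The matrices $\I_k=G_k'\Omega_k^{-1}G_k$ increase with $k$.

\begin{theorem}\label{th:infinite}
Let $r=\infty$, let Assumptions A, B and C hold, and suppose $\I=\lim\I_k$ is finite. Then $G_k'\Omega_k^{-1}d_t^k$ has a mean square limit $S_t$, and the conclusions of Theorem \ref{th:finite} hold with this $\I$ and this $S_t$.
\end{theorem}

Thus the posterior attains the greatest lower bound of the variances of GMM estimators based on finitely many of the moments.

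\subsection{Learning the process}

The posterior also recovers every finite dimensional distribution of the data.

\begin{proposition}\label{p:cons}
Under the conditions of either theorem, let $\psi$ be a bounded measurable function of finitely many $Z_t$. Then $\Pi(|\E_Q\psi-\E_P\psi|>\delta\,|\,Z)\to0$ in probability for every $\delta>0$.
\end{proposition}

\section{Conditional moment restrictions}\label{s:cond}

\subsection{Chamberlain's bound}

Let $X_t\in\R^d$ be a function of $Z_t$, and let $\rho$ be a scalar residual with
\[
\E\{\rho(Z_t,\beta_0)\,|\,X_t,Z_{t-1},Z_{t-2},\dots\}=0 .
\]
For i.i.d.\ data this is the usual conditional moment model. Map $X_t$ into the cube $[-1,1]^d$ by applying $(2/\pi)\arctan$ to each coordinate. Let $v_1=1,v_2,\dots$ be the monomials in the new coordinates, ordered by degree, and take $g_k=2^{-k}\rho\,v_k$. Put $\bar\rho(X,\beta)=\E\{\rho(Z_t,\beta)|X_t=X\}$ and $\varsigma^2(X)=\E\{\rho(Z_t,\beta_0)^2|X_t=X\}$.

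\begin{corollary}\label{cor}
Let Assumption A hold, let $\beta_0$ be interior to $\Theta$, and let $\pi$ be continuous and positive there. Suppose that for some $\delta>0$ the following hold.
\begin{enumerate}
\item[(i)] $\E\sup_\beta|\rho(Z_t,\beta)|^{2+\delta}<\infty$, and $(Z_t)$ has strong mixing coefficients $O(j^{-\theta})$ with $\theta>(2+\delta)/\delta$.
\item[(ii)] $\E\sup_{|\tilde\beta-\beta|\le u}|\rho(Z_t,\tilde\beta)-\rho(Z_t,\beta)|^j\le Cu$ for $j=1,2$ and all $\beta$ and $u$.
\item[(iii)] $\bar\rho(X_t,\beta)=0$ almost surely only if $\beta=\beta_0$. For some function $\dot\rho$ and some $\delta_1>0$,
\[
\E|\bar\rho(X_t,\beta)-\dot\rho(X_t)'(\beta-\beta_0)|\le C|\beta-\beta_0|^{1+\delta_1}.
\]
\item[(iv)] The law of $X_t$ has a nonzero absolutely continuous part, $\varsigma^2(X_t)>0$ almost surely, and the matrix
\[
\I=\E\{\dot\rho(X_t)\dot\rho(X_t)'/\varsigma^2(X_t)\}
\]
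is finite and nonsingular.
\end{enumerate}
Then \eqref{bvm} holds with this $\I$ and with $S_t=\rho(Z_t,\beta_0)\dot\rho(X_t)/\varsigma^2(X_t)$.
\end{corollary}

The matrix $\I^{-1}$ is the bound of Chamberlain (1987). The functions $\dot\rho$ and $\varsigma^2$ need only be measurable, and the dimension $d$ is unrestricted.

\begin{example}[Instrumental quantile regression]
Let $\rho=1(Y\le W'\beta)-\tau$ with $W$ bounded. Condition (ii) and the expansion in (iii) hold if the density of $Y$ given $(W,X)$ is uniformly bounded and uniformly Lipschitz in $y$.
\end{example}

\subsection{A prior on the exact model}

When $r=\infty$, a draw from $\Pi$ is only required to satisfy the first $K_\ell$ moments. For regression and instrumental variable models all of them can be imposed. The device is in the spirit of the missing support of Bornn et al.\ (2019): rare blocks, which are never observed, absorb the remaining discrepancy.

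Let $Z_t=(Y_t,W_t)$ and $\rho=Y-\Phi(W,\beta)$, with $X_t$ a function of $W_t$. Define $\Pi^*$ by changing step 4 of the prior. Each block is altered, independently, with probability $1/(\ell+1)$. In an altered block every $Y$ is replaced by $\Phi(W,\beta)-\ell\rho$, rounded at random to an adjacent integer without changing its mean.

\begin{proposition}\label{p:exact}
Let Assumption A hold. Under $\Pi^*$, almost surely $\E_Q\{\rho(Z_t,\beta)|X_t\}=0$. If $P(Y_t\in\mathbb Z)=0$, then Corollary \ref{cor} holds for $\Pi^*$.
\end{proposition}

\section{Conclusions}\label{s:conc}

Efficient GMM inference for time series is the large sample limit of ordinary Bayesian updating from one proper prior. The optimal weights come from conditioning on the moments, and the long run variance comes from the blocks. The block length, and with it the number of instruments, grows with the sample through Bayes' rule.

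The results are first order and pointwise in $P$, and they assume correct specification and strong identification. The order of the block length is set by the absence of repetitions and not by the strength of the dependence. Base measures which let it adapt to that strength, and performance in small samples, remain to be studied.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Blackwell, D. and J. B. MacQueen (1973). Ferguson distributions via P\'olya urn schemes. \emph{Ann. Statist.} 1.

Bornn, L., N. Shephard and R. Solgi (2019). Moment conditions and Bayesian non-parametrics. \emph{J. R. Statist. Soc. B} 81. arXiv:1507.08645.

Brudnyi, Yu. A. and M. I. Ganzburg (1973). On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izv.} 7.

Carlstein, E. (1986). The use of subseries values for estimating the variance of a general statistic from a stationary sequence. \emph{Ann. Statist.} 14.

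Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. \emph{J. Econometrics} 34.

Chamberlain, G. and G. W. Imbens (2003). Nonparametric applications of Bayesian inference. \emph{J. Bus. Econ. Statist.} 21.

Chernozhukov, V. and H. Hong (2003). An MCMC approach to classical estimation. \emph{J. Econometrics} 115.

Chib, S., M. Shin and A. Simoni (2018). Bayesian estimation and comparison of moment condition models. \emph{J. Amer. Statist. Assoc.} 113.

Chib, S., M. Shin and A. Simoni (2022). Bayesian estimation and comparison of conditional moment models. \emph{J. R. Statist. Soc. B} 84.

Donald, S. G., G. W. Imbens and W. K. Newey (2003). Empirical likelihood estimation and consistent tests with conditional moment restrictions. \emph{J. Econometrics} 117.

Ferguson, T. S. (1973). A Bayesian analysis of some nonparametric problems. \emph{Ann. Statist.} 1.

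Gordin, M. and M. Peligrad (2011). On the functional central limit theorem via martingale approximation. \emph{Bernoulli} 17.

Goulet Coulombe, P. (2020). The macroeconomy as a random forest. arXiv:2006.12724.

Hansen, L. P. (1982). Large sample properties of generalized method of moments estimators. \emph{Econometrica} 50.

Hansen, L. P. (1985). A method for calculating bounds on the asymptotic covariance matrices of generalized method of moments estimators. \emph{J. Econometrics} 30.

Kessler, D. C., P. D. Hoff and D. B. Dunson (2015). Marginally specified priors for non-parametric Bayesian estimation. \emph{J. R. Statist. Soc. B} 77.

Kim, J.-Y. (2002). Limited information likelihood and Bayesian analysis. \emph{J. Econometrics} 107.

Kitamura, Y. (1997). Empirical likelihood methods with weakly dependent processes. \emph{Ann. Statist.} 25.

Kitamura, Y. and T. Otsu (2011). Bayesian analysis of moment condition models using nonparametric priors. Manuscript, Yale University.

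K\"unsch, H. R. (1989). The jackknife and the bootstrap for general stationary observations. \emph{Ann. Statist.} 17.

Lee, J., K. Lee, J. Lee and S. Jo (2025). Conditional Dirichlet processes and functional condition models. arXiv:2506.15932.

Lazar, N. A. (2003). Bayesian empirical likelihood. \emph{Biometrika} 90.

Li, J., S. Kankanala and V. Ro\v{c}kov\'a (2026). Empirical likelihood with generative AI. arXiv:2606.00425.

Norets, A. (2015). Bayesian regression with nonparametric heteroskedasticity. \emph{J. Econometrics} 185.

Pakes, A. and D. Pollard (1989). Simulation and the asymptotics of optimization estimators. \emph{Econometrica} 57.

Rubin, D. B. (1981). The Bayesian bootstrap. \emph{Ann. Statist.} 9.

Schennach, S. M. (2005). Bayesian exponentially tilted empirical likelihood. \emph{Biometrika} 92.

Sueishi, N. (2024). Large sample justifications for the Bayesian empirical likelihood. \emph{Econometric Theory} 40.

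Walker, C. D. (2024). Semiparametric Bayesian inference for a conditional moment equality model. arXiv:2410.16017.

}

\appendix
\section{Appendices}

Constants $c,C$ may change from line to line. The $E_i$ are independent standard exponential variables, and $\nd_\Sigma$ is the $\mathcal N(0,\Sigma)$ density. We often drop the subscripts from $K_\ell$, $a_\ell$, $\alpha_\ell$, $x_{\ell,\beta}$ and $q_{\ell,\beta}$. We use the elementary bound
\begin{equation}\label{cauchy}
(2\pi)^{-K}\int_{\R^K}(1+|t|^2)^{-(K+1)/2}\dd t\le1 .
\end{equation}

\subsection{Proof of Proposition \ref{p:urn}}

Differentiate $\int\varphi_\mu(ut)\,\dd t=u^{-K}\int\varphi_\mu(t)\,\dd t$ at $u=1$. For $u\ge1/2$ the derivative of the integrand is bounded by $2\mu(1)|\varphi_\mu(t/2)|$. At $u=1$ it equals $\varphi_\mu(t)\{\int(1-\ii t'x)^{-1}\dd\mu-\mu(1)\}$. Since $\varphi_{\mu+\delta_b}(t)=\varphi_\mu(t)/\{1-\ii t'x(b)\}$, we get
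\begin{equation}\label{id1}
\int q(\mu+\delta_b)\,\mu(\dd b)=\{\mu(1)-K\}\,q(\mu).
\end{equation}
Next, $\nabla\varphi_\mu=\ii\int x(b)\varphi_{\mu+\delta_b}\,\mu(\dd b)$. Both $\varphi_\mu$ and its gradient are integrable, so the gradient integrates to zero:
\begin{equation}\label{id2}
\int x(b)\,q(\mu+\delta_b)\,\mu(\dd b)=0 .
\end{equation}

By \eqref{id1} the measures \eqref{urn} are consistent probability laws. They are symmetric, so the theorems of Kolmogorov and de Finetti give a unique law for $F$. The law of $b_1$ has a bounded density with respect to $\alpha$, so $x(b_1)$ is square integrable. Then \eqref{id2} with $\mu=\alpha+\delta_{b_1}$ gives $\E|\int x\,\dd F|^2=\E\,x(b_1)'x(b_2)=0$. Finally, the conditional law of further draws is \eqref{urn} with $\alpha+\sum_i\delta_{b_i}$ in place of $\alpha$. \qed

\subsection{Proof of Proposition \ref{p:prior}}\label{a:prior}

Suppose \eqref{anti} fails for every $c_k$. Then there are unit vectors $u_j$, points $\beta_j$ and numbers $y_j$ with $u_j'g^k(\cdot,\beta_j)-y_j\to0$ in $H$-probability. Along a subsequence $(u_j,\beta_j)\to(u,\beta)$, and $L^1$ continuity makes $u'g^k(\cdot,\beta)$ almost surely constant. This contradicts Assumption A applied to $u$ and $-u$.

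Conditioning on all but one coordinate of a block gives $H^{\otimes\ell}(|u'x|>c_K)\ge c_K$ for unit $u$. Hence
\begin{equation}\label{cf}
|\varphi_{\alpha/2}(t)|=\exp\Big[-\frac a4\int\log\{1+(t'x)^2\}\,\dd H^{\otimes\ell}\Big]\le(1+c_K^2|t|^2)^{-(K+1)/2}.
\end{equation}
Let $Y^{(1)},Y^{(2)}$ be independent with characteristic function $\varphi_{\alpha/2}$. By \eqref{cauchy} each has a continuous density bounded by
\[
c_K^{-K}\le\bar q_\ell:=a_\ell^{K_\ell}=\ell^{o(1)} .
\]
For $\mu=\alpha+\sum_i\delta_{b_i}$, the vector $\Gamma(x)$ has the law of $Y^{(1)}+Y^{(2)}+\sum_iE_ix(b_i)$. Thus $q(\mu)\le\bar q_\ell$.

The vector $Y^{(2)}$ is the absolutely convergent sum of the points $ux(b)$ over a Poisson process with intensity $u^{-1}e^{-u}\dd u\,\alpha(\dd b)/2$. Its support therefore contains the convex cone generated by the support of the law of $x$. By Assumption A this cone lies in no half-space, so $Y^{(2)}$ has full support. The density of $Y^{(1)}$ is positive on some open set, and so $q(\mu)>0$.

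The map $u\mapsto\log(1-\ii u)$ is Lipschitz on $\R$, so $\varphi_\alpha(t)$ is continuous in $\beta$. By \eqref{cf} and dominated convergence, so is $q_{\ell,\beta}(\alpha_\ell)$. The series for $A$ converges uniformly, and hence $A$ is finite, positive and continuous.

The laws \eqref{urn} are measurable in $\beta$. They give all mixed moments of $F$, so $\D(\alpha_\ell,x_{\ell,\beta})$ is a kernel by the monotone class theorem. The uniform origin makes $Q$ stationary, and $\E_Qg^K(Z_t,\beta)=\ell^{-1}\int x\,\dd F=0$. \qed

\subsection{Proof of Proposition \ref{p:post}}\label{a:post}

Given $(\beta,\ell,s)$, the blocks meeting the sample have law \eqref{urn}. Expand $\alpha^{[N]}$ as a sum over partitions of $\{1,\dots,N\}$. In each term, the blocks in a cell of size $j$ equal one draw from $H^{\otimes\ell}$, and the cell contributes the factor $a(j-1)!$.

If two equal blocks share an observed position, the data have a tie. So only two partitions can contribute on samples without ties. One consists of singletons and has weight $a^N$. The other joins only $1$ and $N$, and has weight $\kappa a^{N-1}$. Under each, the data have law $H^{\otimes n}$ and the unobserved positions are independent draws from $H$. The density of the data with respect to $H^{\otimes n}$ is therefore
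\[
\frac{a^{N-1}(a+\kappa)}{(a-K)_N}\,\frac{f_{\ell,s}(\beta)}{q_{\ell,\beta}(\alpha_\ell)} .
\]
Multiplying by the prior weight $\pi(\beta)e^{-\ell^\gamma}q_{\ell,\beta}(\alpha_\ell)/\{\ell A(\beta)\}$ gives \eqref{post}.

Since $a\ge2K+2$, we have $(a-K)_N\ge\max\{(a/2)^N,N!\}$, and so
\begin{equation}\label{omega}
(1+N)^{-N}\le\ell e^{\ell^\gamma}\omega_{\ell,s}\le2\min\{2^N,a^N/N!\}.
\end{equation}
As $N\le n$ and $0<f_{\ell,s}\le\bar q_\ell$, the normalizing constant is finite and positive. \qed

\medskip
Put $\varpi=\pi/A$ and $\mu=\alpha+\sum_i\delta_{B_i}$. The same calculation shows that the posterior of $(\beta,\ell,s,B)$ is proportional to $\varpi(\beta)\omega_{\ell,s}q(\mu)$ times the law of the completion. Given these variables, $F$ has law $\D(\mu,x)$.

\subsection{The block length}

Put $L=(n\log n)^{1/(1+\gamma)}$, so that $L^\gamma=(n/L)\log n$. Because $\gamma>1$, there is $c>0$ with $n^c\le L\le n^{1/2-c}$ for large $n$. Define the window
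\[
\W_n=\{(\ell,s):\ L/15\le\ell\le15L,\ 1\le s\le\ell\}.
\]
It contains at most nine values of $K_\ell$.

\begin{lemma}\label{l:length}
For large $n$,
\[
\max_{\W_n}\omega_{\ell,s}\ge e^{-3L^\gamma},\qquad\sum_{(\ell,s)\notin\W_n}\omega_{\ell,s}\,\bar q_\ell\le e^{-4L^\gamma}.
\]
This remains true if each $\omega_{\ell,s}$ is multiplied by a number in $[2^{-N},1]$.
\end{lemma}

\begin{proof}
We use \eqref{omega}. At $\ell=\lceil L\rceil$ it gives
\[
-\log(2^{-N}\omega_{\ell,s})\le\ell^\gamma+\log\ell+N\log(2+2N)\le\{2+o(1)\}L^\gamma .
\]
If $\ell>15L$, then $2^N\le\exp\{o(L^\gamma)\}$, while $\sum_{\ell>15L}e^{-\ell^\gamma}\bar q_\ell\le Ce^{-7L^\gamma}$. If $\ell<L/15$, then $N\ge15n/L\ge\sqrt n$ and $a=O(\log n)$, so
\[
a^N/N!\le(ea/N)^N\le n^{-N/3}\le e^{-5L^\gamma}.
\]
Since $\sum_\ell e^{-\ell^\gamma}\bar q_\ell<\infty$, the result follows.
\end{proof}

\subsection{Block sums}

In this subsection and in Appendix \ref{a:main}, the index $i$ runs over the interior blocks $2,\dots,N-1$.

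\begin{lemma}\label{l:blocks}
Let Assumption B hold and put $y_i^0=n^{-1/2}\sum_{t\in T_i}g(Z_t,\beta_0)$. Then
\[
\max_{\W_n}\sum_i|y_i^0|^2=O_P(1),\qquad
\max_{\W_n}\Big(\Big\|\sum_iy_i^0y_i^{0\prime}-\Omega\Big\|+\max_i|y_i^0|\Big)=o_P(1).
\]
Under Assumption C the last quantity is $O_P(n^{-c})$ for some $c>0$.
\end{lemma}

\begin{proof}
For a stationary sequence $u=(u_t)$ put $V(u)^2=\max_{\W_n}n^{-1}\sum_i|\sum_{t\in T_i}u_t|^2$. Let $L_1=\lceil15L\rceil$. Every $T_i$ lies in one of the $O(n/L)$ intervals $(jL_1,(j+2)L_1]$. For any $(\ell,s)\in\W_n$, each such interval contains a bounded number of the $T_i$. Hence
\begin{equation}\label{cover}
\E V(u)^2\le\frac CL\,\E\max_{j\le2L_1}\Big|\sum_{t\le j}u_t\Big|^2 .
\end{equation}

Put $U=n^{1/32}$. Let $\tilde d_t$ be $d_t1(|d_t|\le U)$ minus its conditional mean given $d_{t-1},d_{t-2},\dots$. Then $|\tilde d_t|\le2U$ and
\[
\|d_t-\tilde d_t\|_2\le\tau_n:=\|d_t1(|d_t|>U)\|_2\to0 .
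\]
By \eqref{cover} and Doob's inequality,
\begin{equation}\label{V}
V(\tilde d)=O_P(1),\qquad V\{g(Z_\cdot,\beta_0)-\tilde d\}=O_P(\varepsilon_{2L_1}+\tau_n).
\end{equation}
This proves the first assertion.

Let $\tilde y_i=n^{-1/2}\sum_{t\in T_i}\tilde d_t$, and let $C_t$ be the sum of the $\tilde d_j$ which precede $t$ in its block. With $t$ running over interior blocks,
\[
\sum_i\tilde y_i\tilde y_i'=n^{-1}\sum_t\tilde d_t\tilde d_t'+n^{-1}\sum_t(C_t\tilde d_t'+\tilde d_tC_t').
\]
Burkholder's inequality gives $\|\sum_t\chi_t\|_{16}\le C(\sum_t\|\chi_t\|_{16}^2)^{1/2}$ for martingale differences $\chi_t$ in a Hilbert space. Thus $\|C_t\|_{16}\le CU\sqrt L$ and $\|\tilde y_i\|_{16}\le CUn^{-1/4}$. Applied in Hilbert--Schmidt norm, it bounds the $L^{16}$ norm of the last term of the display by $CU^2\sqrt{L/n}\le CU^2n^{-1/4}$.

For large $n$ there are at most $n^2$ triples $(\ell,s,i)$. So that last term and $\max_i|\tilde y_i|$ are $O_P(U^2n^{-1/4+2/16})=O_P(n^{-1/16})$, uniformly on $\W_n$. The first term differs from $n^{-1}\sum_{t\le n}d_td_t'$ by $O_P(\tau_n+U^2L/n)$, also uniformly. By \eqref{V} and the Cauchy--Schwarz inequality, the quantity in the lemma is
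\[
O_P\Big(\varepsilon_{2L_1}+\tau_n+n^{-1/16}+\Big\|n^{-1}\sum_{t\le n}d_td_t'-\Omega\Big\|\Big).
\]
This tends to zero by the ergodic theorem. Under Assumption C, $\tau_n\le CU^{-\delta/2}$ and every term has a polynomial rate.
\end{proof}

\subsection{A local limit theorem}

\begin{lemma}\label{l:llt}
Let $y_i\in\R^K$ be finitely many fixed vectors. Put
\[
W=\sum_i(E_i-1)y_i,\qquad\Sigma=\sum_iy_iy_i',\qquad\sigma^2=\operatorname{tr}\Sigma,\qquad\eta=\max_i|y_i| .
\]
\begin{enumerate}
\item[(a)] For $u>0$, $\Pr(|W|\ge u)\le3K\exp\{-u/(2\sigma\sqrt K)\}$.
\item[(b)] Let $0<\lambda\le1$, $\nu=K+4$ and $\Lambda=(\nu/\lambda)^\nu$. If $\Sigma\ge\lambda I$ and $9\nu\eta^2\le\lambda$, then $W$ has a continuous density $f_W$, and for all $y$,
\[
|f_W(y)-\nd_\Sigma(y)|\le\Lambda\eta,\qquad f_W(y)\le\Lambda e^{\sigma^2-|y|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $|v|\le1/2$ we have $-v-\log(1-v)\le v^2$. Hence $\E e^{\theta'W}\le e^{|\theta|^2\sigma^2}$ whenever $|\theta|\eta\le1/2$. Part (a) follows on taking $\theta$ to be each of the $2K$ signed coordinate vectors divided by $2\sigma$.

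For (b), let $\psi$ be the characteristic function of $\Sigma^{-1/2}W$, and put $v_i=t'\Sigma^{-1/2}y_i$. Then $\sum v_i^2=|t|^2$ and $v_i^2\le|t|^2/\nu$. Concavity of the logarithm gives
\[
|\psi(t)|=\prod_i(1+v_i^2)^{-1/2}\le(1+|t|^2/\nu)^{-\nu/2}.
\]
So far we have used only $\Sigma\ge\lambda I$ and $\nu\eta^2\le\lambda$. Under these two conditions, Fourier inversion and \eqref{cauchy} give
\begin{equation}\label{sup}
\sup f_W\le(\nu/\lambda)^{K/2}.
\end{equation}

The function $e^{-|t|^2/2}$ obeys the same bound as $|\psi|$. For real $v$, $|-\ii v-\log(1-\ii v)+v^2/2|\le|v|^3/3$. Also $|e^z-e^w|\le|z-w|\max(|e^z|,|e^w|)$. Therefore
\[
|\psi(t)-e^{-|t|^2/2}|\le\eta\lambda^{-1/2}|t|^3(1+|t|^2/\nu)^{-\nu/2}
\le\eta\lambda^{-1/2}\nu^{3/2}(1+|t|^2/\nu)^{-(K+1)/2}.
\]
Inversion gives $|f_W-\nd_\Sigma|\le\eta\lambda^{-(K+1)/2}\nu^{(K+3)/2}\le\Lambda\eta$.

Finally, take a unit vector $\theta$ with $\theta'y=|y|$, and tilt the law of $W$ by $e^{\theta'W}$. Up to a translation this replaces $y_i$ by $y_i/(1-\theta'y_i)$. The multipliers lie in $[2/3,2]$, so \eqref{sup} applies to the tilted law with $4\lambda/9$ and $2\eta$ in place of $\lambda$ and $\eta$. Thus $f_W(y)\le e^{\sigma^2-|y|}\{9\nu/(4\lambda)\}^{K/2}\le\Lambda e^{\sigma^2-|y|}$.
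\end{proof}

\subsection{Proof of Theorems \ref{th:finite} and \ref{th:infinite}}\label{a:main}

Except where terms outside the window are mentioned, all estimates are uniform over $(\ell,s)\in\W_n$. Inequalities involving the data hold with probability tending to one. We write $\Pr^*$ and $\E^*$ for probability and expectation given the data. Put $h=\sqrt n(\beta-\beta_0)$ and $\xi=n^{-1/2}\sum_{t\le n}d_t$.

Some finite truncation of $G$ is injective. Outside any neighborhood of $\beta_0$, the increasing open sets $\{m^k\ne0\}$ cover a compact set. So there is a finite $k_0\le r$ such that $G_{k_0}$ is injective and
\begin{equation}\label{ident}
|m^{k_0}(\beta)|\ge c|\beta-\beta_0|\quad\text{on }\Theta .
\end{equation}
For large $n$, $K\ge k_0$ throughout the window. Let $\lambda=\frac12\min\{1,\lambda_{\min}(\Omega_K)\}$ and define $\Lambda$ as in Lemma \ref{l:llt}. Then $\Lambda$ is constant if $r<\infty$. If $r=\infty$, then $\Lambda=n^{o(1)}$ by Assumption C and $K=O(\log\log n)$.

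\paragraph{Step 1: the Gaussian likelihood.}
Put $S_{t,k}=G_k'\Omega_k^{-1}d_t^k$. For $k\le j$ we have $\E S_{t,k}S_{t,j}'=\I_k$, so $S_{t,j}-S_{t,k}$ has variance $\I_j-\I_k$. Hence $S_t$ exists when $r=\infty$. In both cases $S_t$ is a stationary ergodic martingale difference with variance $\I$. The martingale central limit theorem gives the limit law of $\Delta_n$.

Completing the square,
\[
\nd_{\Omega_K}(\xi^K+G_Kh)=J_K\,\nd_{\I_K^{-1}}(h-\Delta_{n,K}),\qquad\Delta_{n,K}=-\I_K^{-1}G_K'\Omega_K^{-1}\xi^K,
\]
where $J_K$ does not depend on $h$. There are at most nine values of $K$. For these, $\I_K\to\I$ and $\E|\Delta_{n,K}-\Delta_n|^2\to0$. Thus
\begin{equation}\label{gauss}
\int\big|\nd_{\Omega_K}(\xi^K+G_Kh)-J_K\,\nd_{\I^{-1}}(h-\Delta_n)\big|\,\dd h=o_P(1)\,J_K .
\end{equation}
Taking $h=0$ and using $\I_K\le\I$ gives $J_K\ge c\,\nd_{\Omega_K}(\xi^K)$. Since $\|\Omega\|<\infty$ and $\E\,\xi^{K\prime}\Omega_K^{-1}\xi^K=K$,
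\begin{equation}\label{J}
1/J_K\le\exp\{O_P(K)\}.
\end{equation}
This is $O_P(1)$ if $r<\infty$, and $o_P(n^c)$ for every $c>0$ if $r=\infty$.

\paragraph{Step 2: the exact likelihood.}
Put $y_i(\beta)=n^{-1/2}\sum_{t\in T_i}g^K(Z_t,\beta)$ and $\zeta=\sum_iy_i(\beta)$. Define $W,\Sigma,\sigma,\eta$ from these vectors as in Lemma \ref{l:llt}. Then
\[
\Lk(h):=n^{K/2}f_{\ell,s}(\beta_0+h/\sqrt n)
\]
is the value at zero of the continuous density, given the data, of $\zeta+W+R$. Here
\[
R=n^{-1/2}\{Y^{(1)}+Y^{(2)}+E_1x(B_1)+E_Nx(B_N)\}
\]
is independent of $W$. Let $\bar R$ be $n^{-1/2}$ times the sum of the norms of the four terms in braces.

We claim that for some $\epsilon>0$, uniformly in $\beta\in\Theta$,
\begin{align}
&\E^*\bar R\le n^{-\epsilon},\qquad{\Pr}^*(\bar R>1)\le\exp(-n^\epsilon),\label{e1}\\
&\sum_i|y_i(\beta)-y_i(\beta_0)|^2\le n^{-2\epsilon}(1+|h|),\label{e2}\\
&|\zeta-\xi^K-\sqrt n\,m^K(\beta)|\le O_P(\varepsilon_n)+n^{-\epsilon}+D_n(1+|h|).\label{e3}
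\end{align}

Let $\bar M$ be the sum of $M(Z_t)$ over the first and last $\lceil15L\rceil$ observations. Assumption B gives $\E M(Z_t)<\infty$, so $\bar M=O_P(L)$. For integers $k\ge1$, Assumption A gives $\|M\|_{L^k(H)}\le Ck$. A gamma process is the product of its mass and an independent Dirichlet process, so Jensen's inequality gives $\|Y^{(j)}\|_k\le(a+k)\ell\,Ck$. Hence, for $\epsilon$ small enough,
\[
(\E^*\bar R^k)^{1/k}\le Ck^2n^{-1/2}(aL+\bar M)\le k^2n^{-3\epsilon}\quad\text{for all }k .
\]
The choices $k=1$ and $k=\lceil n^\epsilon\rceil$ yield \eqref{e1}.

By Cauchy--Schwarz, the left side of \eqref{e2} is at most $15Ln^{-1}\sum_t|g(Z_t,\beta)-g(Z_t,\beta_0)|^2$. Apply Assumption B(c) and Markov's inequality at the $O(\log n)$ radii $2^j/\sqrt n$, $j\ge0$, needed to cover $\Theta$. This bounds it by $O_P(Ln^{-1/2}\log n)(1+|h|)$, which proves \eqref{e2}.

Finally $|\zeta-\sqrt n\,\bar g_n^K(\beta)|\le\bar M/\sqrt n$, so \eqref{e3} follows from the definitions of $\varepsilon_n$ and $D_n$. With \eqref{ident} it implies
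\begin{equation}\label{signal}
|\zeta|\ge c|h|-O_P(1).
\end{equation}

\paragraph{Step 3: distant parameters.}
Fix $\epsilon_1\in(0,\epsilon)$ and let $|h|>n^{\epsilon_1}$. By \eqref{signal}, \eqref{e2} and Lemma \ref{l:blocks}, $|\zeta|\ge c|h|\ge4$ and $\sigma\le|h|^{1/2}$.

If independent vectors $U_1,U_2$ have densities bounded by $D$, the convolution formula bounds the density of their sum at $y$ by
\[
D\{\Pr(|U_1|\ge|y|/2)+\Pr(|U_2|\ge|y|/2)\}.
\]
Apply this at $y=-\zeta$ with $U_1=Y^{(1)}/\sqrt n$ and $U_2=W+R-U_1$. The latter has the independent summand $Y^{(2)}/\sqrt n$, so we may take $D=n^{K/2}\bar q_\ell\le\exp\{(\log n)^2\}$. By \eqref{e1} and Lemma \ref{l:llt}(a),
\begin{equation}\label{far}
\Lk(h)\le D\,\{2{\Pr}^*(\bar R>1)+{\Pr}^*(|W|\ge|\zeta|/4)\}\le\exp(-n^{\epsilon_1/3}).
\end{equation}

\paragraph{Step 4: nearby parameters.}
Let $|h|\le n^{\epsilon_1}$. By \eqref{e2} and Lemma \ref{l:blocks}, $\sigma=O_P(1)$, while $\eta$ and $\|\Sigma-\Omega_K\|$ tend to zero uniformly. When $r=\infty$ they do so at a polynomial rate. So Lemma \ref{l:llt}(b) applies.

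Differentiating the normal density shows that, for $\Sigma_1,\Sigma_2\ge\lambda I$,
\[
|\nd_{\Sigma_1}(u_1)-\nd_{\Sigma_2}(u_2)|\le\Lambda(|u_1-u_2|+\|\Sigma_1-\Sigma_2\|).
\]
Since $\Lk(h)=\E^*f_W(-\zeta-R)$, we obtain
\begin{equation}\label{near}
|\Lk(h)-\nd_{\Omega_K}(\xi^K+G_Kh)|\le\Lambda\big(\eta+\E^*\bar R+\|\Sigma-\Omega_K\|+|\zeta-\xi^K-G_Kh|\big).
\end{equation}
We now show that
\begin{equation}\label{L1}
\int_{|h|\le n^{\epsilon_1}}|\Lk(h)-\nd_{\Omega_K}(\xi^K+G_Kh)|\,\dd h=o_P(1)\,J_K .
\end{equation}

Suppose $r<\infty$. By \eqref{e3} and differentiability of $m$, the right side of \eqref{near} tends to zero uniformly on bounded sets of $h$. The second bound of Lemma \ref{l:llt}(b), with \eqref{e1} and \eqref{signal}, gives
\[
\Lk(h)\le\Lambda e^{\sigma^2}\{e^{1-|\zeta|}+{\Pr}^*(\bar R>1)\}\le O_P(1)\{e^{-c|h|}+\exp(-n^\epsilon)\}.
\]
The normal term is also at most $O_P(1)e^{-c|h|}$. So the integral is $o_P(1)$, and \eqref{J} gives \eqref{L1}.

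Suppose $r=\infty$. By Assumption C, Lemma \ref{l:blocks} and \eqref{e1}--\eqref{e3}, the right side of \eqref{near} is at most $n^{-\epsilon_2}(1+|h|)^2$, where $\epsilon_2>0$ does not depend on $\epsilon_1$. Choose $\epsilon_1<\min\{\epsilon,\epsilon_2/(p+3)\}$. The integral is then at most $Cn^{-\epsilon_1}$, and \eqref{J} again gives \eqref{L1}.

\paragraph{Step 5: summing over blocks.}
The function $\varpi=\pi/A$ is integrable, and it is continuous and positive at $\beta_0$. Extend $\varpi f_{\ell,s}$ by zero outside $\Theta$. Then \eqref{gauss}, \eqref{J}, \eqref{far} and \eqref{L1} give
\begin{equation}\label{each}
\int\big|\varpi(\beta_0+h/\sqrt n)\Lk(h)-\varpi(\beta_0)J_K\,\nd_{\I^{-1}}(h-\Delta_n)\big|\,\dd h=o_P(1)\,J_K .
\end{equation}
So the posterior of $h$ given $(\ell,s)$ is within $o_P(1)$ of $\mathcal N(\Delta_n,\I^{-1})$ in total variation, uniformly on $\W_n$. It also follows from \eqref{each} and \eqref{J} that, on $\W_n$,
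\begin{equation}\label{denom}
\int\varpi f_{\ell,s}\,\dd\beta=n^{-(K+p)/2}\varpi(\beta_0)J_K\{1+o_P(1)\}\ge\exp\{-(\log n)^2\}.
\end{equation}
Outside $\W_n$ we use $f_{\ell,s}\le\bar q_\ell$. By Lemma \ref{l:length}, the posterior probability that $(\ell,s)\notin\W_n$ is at most $C\exp\{(\log n)^2-L^\gamma\}$, which tends to zero. This proves \eqref{bvm}. \qed

\subsection{Proof of Proposition \ref{p:cons}}

We may suppose that $|\psi|\le1$, that $\psi$ depends on $j$ consecutive coordinates, and that $(\ell,s)\in\W_n$. For a block $b$ put $\psi_\ell(b)=\ell^{-1}\sum_{t\le\ell-j+1}\psi(z_t,\dots,z_{t+j-1})$. Then $\E_Q\psi=F(\psi_\ell)+O(j/\ell)$. The average $\bar\psi=N^{-1}\sum_{i=1}^N\psi_\ell(B_i)$ is within $O(j/L+L/n)$ of the sample average of $\psi$, which tends to $\E_P\psi$. So it suffices to control $F(v)$, where $v=\psi_\ell-\bar\psi$.

Condition on $(\beta,\ell,s,B)$. Write $\Gamma=\Gamma_0+\sum_{i=1}^NE_i\delta_{B_i}$, where $\Gamma_0$ is an independent gamma process with shape $\alpha$. The Mecke formula for the jumps of $\Gamma$ reads $\E\{\Gamma(\dd b)\Psi(\Gamma)\}=\mu(\dd b)\,\E\Psi(\Gamma+E_0\delta_b)$.

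For a random variable $V\ge0$, let $\langle V\rangle$ be the upper limit, as $u\downarrow0$, of $\E\{V;|\Gamma(x)|\le u\}$ divided by the volume of the ball of radius $u$. Let $k$ be even. Iterating the Mecke formula and comparing with \eqref{urn} gives
\[
\langle\Gamma(v)^k\rangle=\int\prod_{i\le k}v(b_i)\,q\Big(\mu+\sum_{i\le k}\delta_{b_i}\Big)\mu^{[k]}(\dd b)=(a+N-K)_k\,q(\mu)\,\E F(v)^k .
\]
The same formula applied to $\Gamma_0$ gives $\langle\Gamma_0(1)^k\rangle\le(a)_k\,\bar q_\ell$. Given the $E_i$, the density of $\Gamma(x)$ is at most $\bar q_\ell$. Since $\sum_iv(B_i)=0$, Lemma \ref{l:llt}(a) gives
\[
\Big\langle\Big\{\sum_iE_iv(B_i)\Big\}^k\Big\rangle\le\bar q_\ell\,(Ck\sqrt N)^k .
\]
Now $|\Gamma(v)|\le2\Gamma_0(1)+|\sum_iE_iv(B_i)|$ and $a\le\sqrt N$. Hence $q(\mu)\E F(v)^k\le\bar q_\ell(Ck/\sqrt N)^k$.

Take $k=2\lceil N^{1/4}\rceil$ and note that $N\ge\sqrt n$ for large $n$. Markov's inequality gives $q(\mu)\Pr\{|F(v)|>\delta/2\}\le\exp(-n^{1/8})$. Integrate this against the weights described at the end of Appendix \ref{a:post}, and divide by \eqref{denom}. \qed

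\subsection{Proof of Corollary \ref{cor}}

We verify the hypotheses of Theorem \ref{th:infinite}. Strong mixing implies ergodicity. We take $d_t=g(Z_t,\beta_0)$, so $\varepsilon_n=0$. Since $|v_k|\le1$, the moment conditions in Assumptions B and C follow from (i) and (ii).

\paragraph{Identification and information.}
Continuity of $m$ follows from (ii). Its expansion follows from (iii), and the $k$th row of $G$ is $2^{-k}\E v_k\dot\rho'$. A finite signed measure on the cube is determined by its moments. So $m$ vanishes only at $\beta_0$, by (iii), and $G$ is injective, by (iv).

With $S_t$ as in the corollary, $G_k=\E d_t^kS_t'$. Hence $G_k'\Omega_k^{-1}d_t^k$ is the projection of $S_t$ on the span of $d_t^k$. Polynomials are dense in $L^2$ of any finite measure on the cube, in particular the law of the transformed $X_t$ weighted by $\varsigma^2$. So these projections converge to $S_t$, and $\I_k\to\I$.

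\paragraph{Eigenvalues.}
By (iv), that weighted law dominates a positive multiple of Lebesgue measure on some set $\mathcal A$ of positive volume. For a unit vector $u$ put $\phi=\sum_{j\le k}u_j2^{-j}v_j$. Then $u'\Omega_ku\ge c\int_{\mathcal A}\phi^2$. Let $\mathcal A_1$ be the subset of $\mathcal A$ where $\phi^2$ is at most twice its average over $\mathcal A$. It has at least half the volume of $\mathcal A$.

The inequality of Brudnyi and Ganzburg (1973) states that a polynomial of degree at most $k$ satisfies
\[
\sup_{[-1,1]^d}|\phi|\le\{4d\,2^d/\mathrm{vol}(\mathcal A_1)\}^k\sup_{\mathcal A_1}|\phi| .
\]
Expansion in Chebyshev polynomials shows that each coefficient of $\phi$ is at most $C^k$ times the left side. Some coefficient has size at least $2^{-k}k^{-1/2}$. Thus $\lambda_{\min}(\Omega_k)\ge C^{-k}$.

\paragraph{The sample variance.}
Truncate $\rho(Z_t,\beta_0)^2$ at $U$. The mixing coefficients are summable, so the centered sample mean of $\rho^2v_jv_k$ has $L^1$ norm at most $C(Un^{-1/2}+U^{-\delta/2})$, uniformly in $j$ and $k$. Take $U=n^{1/4}$ and sum with weights $2^{-j-k}$. This gives a polynomial rate for $\|n^{-1}\sum d_td_t'-\Omega\|$.

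\paragraph{Equicontinuity.}
Write $\mathbb G_nf=n^{-1/2}\sum_t\{f(Z_t)-\E f\}$. Choose $\delta_2\in(0,\delta)$ with $\theta>(2+\delta_2)/\delta_2$. Davydov's covariance inequality bounds the lag $j$ covariance of $f(Z_t)$ by $Cj^{-\theta\delta_2/(2+\delta_2)}\|f\|_{2+\delta_2}^2$. Hence $\|\mathbb G_nf\|_2\le C\|f\|_{2+\delta_2}$. Interpolating between (i) and (ii), the oscillation of $\rho$ over a ball of radius $u$ has $L^{2+\delta_2}$ norm at most $Cu^\vartheta$, for some $\vartheta\in(0,1)$.

Fix $k$ and put $f_\beta=\{\rho(\cdot,\beta)-\rho(\cdot,\beta_0)\}v_k$. For $0<\tau\le1$, cover $\{\beta\in\Theta:|\beta-\beta_0|\le u\}$ by at most $C\tau^{-p}$ balls of radius $\tau u$, with centers $\beta_j$ in that set. Let $o_j$ be the supremum of $|\rho(\cdot,\beta)-\rho(\cdot,\beta_j)|$ over the $j$th ball. On this ball,
\[
|\mathbb G_nf_\beta|\le|\mathbb G_nf_{\beta_j}|+|\mathbb G_no_j|+2\sqrt n\,\E o_j .
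\]
Therefore, for $u\ge n^{-1/2}$,
\[
\frac1{\sqrt n\,u}\Big\|\sup_{|\beta-\beta_0|\le u}|\mathbb G_nf_\beta|\Big\|_2\le C\Big(\frac{\tau^{-p/2}u^\vartheta}{\sqrt n\,u}+\tau\Big)\le C(\tau^{-p/2}n^{-\vartheta/2}+\tau).
\]
Take $\tau=n^{-\vartheta/(p+2)}$. Sum over the $O(\log n)$ radii $u=2^j/\sqrt n$, and then over $k$ with weights $2^{-k}$. This gives $\|D_n\|_2\le Cn^{-\vartheta/(p+2)}\log n$. \qed

\subsection{Proof of Proposition \ref{p:exact}}

Since $g_1=\rho/2$, Assumption A and \eqref{urn} make the residual integrable under almost every $Q$. Condition on the original block and on the position within it. These determine $X_t$, and the expected residual is
\[
\frac{\ell}{\ell+1}\,\rho-\frac1{\ell+1}\,\ell\rho=0 .
\]
This proves the first claim.

If no observed $Y_t$ is an integer, none of the $N$ blocks meeting the sample was altered. On such samples the posterior under $\Pi^*$ is \eqref{post} with $\omega_{\ell,s}$ multiplied by $\{\ell/(\ell+1)\}^N\in[2^{-N},1]$. The weights enter Appendix \ref{a:main} only through Lemma \ref{l:length}, which allows this factor. \qed

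\end{document}
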